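\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}

\title{Unknotted Spheres That Bound No Smooth Minimal Submanifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $k\geq 4$ and $n\geq k+3$ we construct an open set of unknotted $k$-spheres in $\R^n$, none of which bounds a smooth compact immersed minimal submanifold of any topological type. Every stationary integral varifold spanning one of them has a singular set of dimension at least $k-4$. In particular, generic regularity fails for the oriented Plateau problem already in codimension two. When $n\leq 2k-1$ we further show that the singularities can be forced to lie on the boundary. The obstruction is a $\mathbb{Z}_2$-valued invariant that compares framings along intersection circles, as does Galt's invariant for transverse coassociatives.
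\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns Plateau's problem for a smooth closed submanifold $\Gamma^k\subset\R^n$. We write $d=k+1$ for the dimension of a solution and $c=n-d$ for its codimension. Weak solutions may be singular, and Yau \cite[Problem 108]{Y82} and White \cite[Problem 5.16]{B86} asked whether singularities of area-minimizers disappear when the data are perturbed. For hypersurfaces much is known. Oriented minimizers are always smooth near the boundary \cite{HS79}, and for generic $\Gamma$ they are smooth everywhere if $d\leq 10$ \cite{HS85}\cite{CMS23}\cite{CMSW25}. White \cite{W19} proved generic regularity for two-dimensional minimizers in any codimension.

In the other direction, Liu \cite{L22} found open sets of metrics on closed manifolds for which all minimizers in an integral homology class are singular, provided $d\geq5$ and $c\geq3$, or $3\leq c\leq d\leq4$. He conjectured that codimension two is generically smooth, and later showed that it is not if coefficients are taken mod $2$ \cite{L26}. Carlotto, Li and Wang \cite{CLW26} exhibited minimal submanifolds with isolated singularities that persist on open sets of metrics. These results leave open what happens for oriented minimizers in codimension two. They also do not exclude smooth solutions that fail to minimize. At the boundary, the regular points of an oriented minimizer are dense \cite{DDHM} and singular points can occur when $c\geq2$, but to our knowledge it was not known whether these can be perturbed away.

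We show that for $d\geq5$ and $c\geq2$ Plateau's problem is not generically solvable in the smooth category, even if $\Gamma$ bounds an embedded disc and all minimal submanifolds are admitted. Our obstructions parallel an idea of Galt \cite{G24}. He considers two coassociative $4$-folds meeting transversely in a $7$-manifold, compares the framings that spin structures induce along each intersection circle, and obtains a sign that obstructs separating them. He also shows that the sign governs whether their generalized connected sum acquires $\mathbb{CP}^2$ summands. Both aspects have counterparts here. A solution that is smooth near $\Gamma$ separates $\Gamma$ from a copy of itself, pushed off along the conormal, and we arrange that a sign of this kind forbids the separation. In a second construction a smooth solution would provide a null-cobordism of $\mathbb{CP}^2$.

\subsection{Main results}
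We say $\Gamma$ is \emph{$\epsilon$-close} to $\Gamma_*$ if $\Gamma=\Psi(\Gamma_*)$ for a smooth diffeomorphism $\Psi$ of $\R^n$ with $\|\Psi-\mathrm{id}\|_{C^2}<\epsilon$. Such $\Gamma$ form a neighborhood of $\Gamma_*$ among smooth submanifolds with the $C^2$ topology. Let $\Gamma_0\subset\R^n$ be any nonempty closed $k$-dimensional submanifold. The main case is the round sphere.

\begin{thm}\label{t1}
Let $k\geq4$ and $n\geq k+3$. There are a submanifold $\Gamma_*$ isotopic to $\Gamma_0$ and $\epsilon>0$ such that every $\Gamma$ that is $\epsilon$-close to $\Gamma_*$ has the following properties:
\begin{enumerate}
\item $\Gamma$ is not the boundary of any smooth compact immersed minimal submanifold, orientable or not.
\item If a stationary integral varifold spans $\Gamma$ and is smooth outside a closed set $K$, then $\cH^{k-4}(K)>0$.
\end{enumerate}
\end{thm}

The terms used here are made precise in Section \ref{s21}. Area-minimizing integral currents give rise to such varifolds, and self-intersections of smooth sheets do not count as singularities. Our second result locates the singularities. Roughly, a boundary singularity is \emph{genuine} if it is not merely a point where another sheet passes through $\Gamma$.

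\begin{thm}\label{t2}
Let $k+3\leq n\leq 2k-1$. There are a submanifold $\Gamma_*$ isotopic to $\Gamma_0$ and $\epsilon>0$ such that, whenever $\Gamma$ is $\epsilon$-close to $\Gamma_*$, the genuine boundary singularities of every stationary integral varifold spanning $\Gamma$ form a set of positive $\cH^{2k-1-n}$ measure.
\end{thm}

The first case of both theorems is that of $4$-spheres in $\R^7$, the dimensions considered in \cite{G24}. Taking $n=k+3$ in Theorem \ref{t2} shows that the boundary regularity theorem of Hardt and Simon \cite{HS79} does not extend to codimension two even for generic boundaries. The hypothesis $n\geq k+3$ cannot be dropped from either theorem, by the results on hypersurfaces quoted above.

Several ingredients have precedents. Lawson and Osserman \cite{LO77} used the Hopf map to give Dirichlet data admitting no minimal \emph{graph}. Haskins and Pacini \cite{HP06} and Liu \cite{L22} obstructed the smoothing of cones by cobordism, Liu using $\mathbb{CP}^2$. Fleschler \cite{F25} forced a singularity on a boundary of multiplicity two by prescribing topologically nontrivial data, and Guaraco and Parise \cite{GP26} proved that White's cone over a M\"obius band, a non-orientable boundary singularity, is area-minimizing. What we add is a way of imposing such topology on \emph{all} solutions through the boundary alone, while keeping the boundary unknotted. It rests on the fact that $d$-dimensional minimal varieties do not notice thin neighborhoods of $(d-2)$-dimensional sets.

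\section{The Obstruction}
Section \ref{s21} collects background on varifolds and barriers. In Section \ref{s22} we define the sign, and in Section \ref{s23} we use it to prove Theorem \ref{t2}. We describe a second family of spheres in Section \ref{s24} and prove Theorem \ref{t1} in Section \ref{s25}. Throughout, $d=k+1\geq5$.

\subsection{Varifolds and barriers}\label{s21}
We refer to \cite{S83} for varifolds, and write $|M|$ for the multiplicity one varifold of a submanifold $M$.

\begin{dfn}
A \emph{stationary integral varifold spanning $\Gamma$} is a compactly supported integral $d$-varifold $V$ in $\R^n$ with $\Gamma\subset\spt V$ and
\begin{equation}\label{e:span}
|\delta V(Z)|\leq\int_\Gamma|Z|\,d\cH^k
\end{equation}
for every $C^1$ vector field $Z$. We say for short that $V$ \emph{spans} $\Gamma$.
\end{dfn}

By the divergence theorem, a minimal immersion of a compact manifold that maps the boundary diffeomorphically onto $\Gamma$ defines such a varifold.

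\begin{dfn}\label{d:sing}
Let $V$ span $\Gamma$.
\begin{enumerate}
\item $V$ is \emph{smooth outside} a closed set $K$ if there is a proper smooth immersion $F:N\to\R^n\setminus K$ of a $d$-manifold with boundary, taking $\partial N$ diffeomorphically onto $\Gamma\setminus K$, such that $V$ is given on $\R^n\setminus K$ by the image of $N$ with a positive integer multiplicity on each component.
\item A point of $\Gamma$ is a \emph{genuine boundary singularity} unless, in some neighborhood of it, $V=|H|+V'$ with $H$ a smooth submanifold with boundary $\Gamma$ and $V'$ a varifold with $\delta V'=0$.
\end{enumerate}
\end{dfn}

The terminology in (2) follows \cite{DDHM}. Where such a decomposition exists, $H$ is minimal and $\delta V(Z)=-\int_\Gamma Z\cdot\nu$, with $\nu$ the inward unit conormal of $H$. So $\nu$ depends only on $V$. It is a continuous unit normal field on the complement in $\Gamma$ of the genuine singularities, and we call it the \emph{conormal} of $V$.

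We use the following combination of Allard's compactness, monotonicity and regularity theorems, in the interior and at the boundary.

\begin{thm}[\cite{A72}\cite{A75}]\label{t:allard}
Let $\Gamma_j\to\Gamma_\infty$ be smooth $k$-submanifolds of $\R^n$ converging locally in $C^2$. Let $V_j$ be integral $d$-varifolds with locally uniformly bounded mass, such that $\Gamma_j\subset\spt V_j$ and $\|\delta V_j\|\leq\cH^k\llcorner\Gamma_j$. Then a subsequence converges to an integral varifold $V_\infty$ with $\Gamma_\infty\subset\spt V_\infty$ and $\|\delta V_\infty\|\leq\cH^k\llcorner\Gamma_\infty$. Suppose $V_\infty=|M|$ for a smooth submanifold $M$ with boundary $\Gamma_\infty$. Then in any given ball, for large $j$, we have $V_j=|M_j|$ for smooth submanifolds $M_j$ with boundary $\Gamma_j$, and $M_j\to M$ in $C^1$.
\end{thm}

For a $C^2$ function $u$, let $\Delta_du$ be the minimum of $\tr_\Pi\Hess u$ over all $d$-planes $\Pi$, that is, the sum of the $d$ smallest eigenvalues of $\Hess u$. Note that $\Delta_d(u+u')\geq\Delta_du+\Delta_du'$. Functions with $\Delta_du\geq0$ are the $d$-plurisubharmonic functions of \cite{HL13}. The next two lemmas are standard (cf. \cite{HL13}\cite{W10}).

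\begin{lem}\label{l:max}
Let $V$ be a $d$-varifold in an open set $U$ and let $u\in C^2(U)$ satisfy $\Delta_du>0$ on $\spt V$. Suppose that for each $\eta>0$ the set $\spt V\cap\{u\geq\eta\}$ is compact and $V$ is stationary near it. Then $u\leq0$ on $\spt V$.
\end{lem}
\begin{proof}
Let $\phi$ be smooth and nondecreasing, zero on $(-\infty,2\eta]$ and positive on $(2\eta,\infty)$. Testing with $\phi(u)\nabla u$ gives
\[
0=\int\big(\phi'(u)|\nabla^\Pi u|^2+\phi(u)\tr_\Pi\Hess u\big)\,dV,
\]
so $V$ has no mass in $\{u>2\eta\}$.
\end{proof}

In particular, a varifold spanning $\Gamma$ is supported in every closed ball containing $\Gamma$. For $\tau>0$ let
\[
\kappa_\tau(X)=-\frac{1}{d-2}(|X|^2+\tau^2)^{1-d/2}.
\]
Then $\nabla\kappa_\tau=(|X|^2+\tau^2)^{-d/2}X$, and differentiating again gives
\begin{equation}\label{e:kernel}
\Delta_d\kappa_\tau\geq d\,\tau^2(|X|^2+\tau^2)^{-1-d/2}>0.
\end{equation}

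\begin{lem}\label{l:polar}
Let $E\subset\R^n$ be a compact $(d-2)$-dimensional submanifold with corners. There are smooth functions $p_\tau<0$ on $\R^n$, for $0<\tau<1$, such that
\begin{enumerate}
\item $\Delta_dp_\tau\geq0$;
\item for each $\gamma>0$, the $p_\tau$ are bounded in $C^2$ on $\{\dist(\cdot,E)\geq\gamma\}$, uniformly in $\tau$;
\item $p_\tau\to-\infty$ uniformly on $E$ as $\tau\to0$.
\end{enumerate}
\end{lem}
\begin{proof}
Set $p_\tau(X)=\int_E\kappa_\tau(X-Y)\,d\cH^{d-2}(Y)$. Then (1) follows from \eqref{e:kernel} and (2) is clear. There are $a,r_0>0$ with $\cH^{d-2}(E\cap B_r(X))\geq ar^{d-2}$ for all $X\in E$ and $r\leq r_0$. Hence, for $X\in E$ and $\tau<r_0$,
\[
-p_\tau(X)=\int_0^\infty\cH^{d-2}(E\cap B_r(X))\frac{r\,dr}{(r^2+\tau^2)^{d/2}}\geq2^{-d/2}a\log\frac{r_0}{\tau}.\qedhere
\]
\end{proof}

Finally, an unknotted sphere can be changed into a submanifold isotopic to $\Gamma_0$ inside an arbitrarily small ball about any of its points, by taking the connected sum with a small copy of $\Gamma_0$. We call this \emph{inserting $\Gamma_0$}.

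\subsection{Spin structures and intersection circles}\label{s22}
Let $c\geq2$ and let $B\subset\R^{c+2}$ be the closed unit ball. Let $G:B\to\R^{c+1}$ be smooth and nonzero on $\partial B$, with $0$ as a regular value. The graph of $G$ and $B\times\{0\}$ are transverse submanifolds of $\R^{2c+3}$ meeting in a finite union of circles $G^{-1}(0)$.

The normal bundle in $B$ of such a circle $C$ has two framings. One comes from the isomorphism $dG$ with $\R^{c+1}$, which here takes the place of the isomorphism supplied in \cite{G24} by the $G_2$-structure. Orient $C$ so that its tangent vector followed by this framing is a positive basis. The other comes from the spin structure of $B$. It is the framing that, preceded by the tangent vector, gives a null-homotopic loop in $\mathrm{GL}^+(c+2)$. This determines it up to homotopy, since $\pi_1\mathrm{GL}^+(c+1)\to\pi_1\mathrm{GL}^+(c+2)\cong\mathbb{Z}_2$ is an isomorphism.

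\begin{dfn}
Set $\mu(C)=-1$ if the two framings are homotopic and $\mu(C)=+1$ otherwise. Let $\mu(G)$ be the product of $\mu(C)$ over all components of $G^{-1}(0)$.
\end{dfn}

The sign convention is ours, chosen so that the product is an invariant. In this flat setting the product is Pontryagin's invariant \cite{P59} of $G/|G|:S^{c+1}\to S^c$, and the next result is his. We recall the proof.

\begin{prop}\label{p:mu}
If $G_0$ and $G_1$ are homotopic through maps that do not vanish on $\partial B$, then $\mu(G_0)=\mu(G_1)$.
\end{prop}
\begin{proof}
We may take the homotopy to be smooth, stationary near its ends, and transverse to $0$. Its zero set is a compact surface $F\subset B\times[0,1]$ with framed normal bundle, hence oriented. Choose a vector field $\xi$ on $F$, nonzero and tangent along $\partial F$, with $m$ zeros, all nondegenerate. Modulo $2$, the number $m$ equals $\chi(F)$ and therefore the number of components of $\partial F$.

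Away from the zeros, $\xi$, its rotation by $\pi/2$ in $TF$, and the normal framing define a map to $\mathrm{GL}^+(c+3)$. This map is essential on a small loop about each zero. It is essential on a boundary circle $C$ exactly when $\mu(C)=+1$. These loops together bound, so the number of circles with $\mu=+1$ is congruent to $m$. Thus the number with $\mu=-1$ is even.
\end{proof}

\begin{exm}\label{e:hopf}
Write $x=(x_1,x_2,x')\in\mathbb{C}\times\mathbb{C}\times\R^{c-2}$ and let
\[
G(x)=\big(|x_1|^2-|x_2|^2-\tfrac14,\ 2\bar x_1x_2,\ x'\big).
\]
The zero set is the circle $x=(\frac12e^{i\theta},0,0)$. Along it, up to order and sign, the tangent vector and the framing given by $dG$ are $(ie^{i\theta},0,0)$, $(e^{i\theta},0,0)$, $(0,e^{i\theta},0)$, $(0,ie^{i\theta},0)$ and a constant frame of $\R^{c-2}$. This loop rotates two planes once each, so it is null-homotopic and $\mu(G)=-1$.
\end{exm}

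From now on $f:S^{c+1}\to S^c$ denotes the restriction of $G/|G|$ to $\partial B$, with $G$ as in Example \ref{e:hopf}.

\begin{cor}\label{c:mu}
There is no continuous nowhere-zero map $W:B\to\R^{c+1}$ with $W\cdot f\geq0$ on $\partial B$.
\end{cor}
\begin{proof}
A close smooth approximation $W'$ of such a map has no zeros and is nowhere a negative multiple of $f$ on $\partial B$. The linear homotopy from $G$ to $W'$ does not vanish on $\partial B$, so $-1=\mu(G)=\mu(W')=1$.
\end{proof}

\subsection{Obstruction to boundary regularity}\label{s23}
Assume $k+3\leq n\leq2k-1$, and put $c=n-k-1\geq2$ and $m=2k-1-n\geq0$. Use coordinates
\[
(x,v,y)\in\R^{c+2}\times\R^m\times\R^{c+1}=\R^n,
\]
so that $P=\{y=0\}$ is a $k$-plane. Define subsets of $P$ by
\[
\Lambda=\{|x|=1,\ |v|\leq1\},\qquad A=\{\tfrac12<|x|<\tfrac32,\ |v|<2\}.
\]
We will construct a sphere containing a piece of $P$, and a barrier that touches it along $\Lambda$ with inward normal $f$.

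\begin{prop}\label{p:barrier}
There are a submanifold $\Gamma_*\subset B_5$ isotopic to $\Gamma_0$, a smooth function $u$ on $\R^n$, and $a>0$ such that
\begin{enumerate}
\item $\Gamma_*$ coincides with $P$ near $\{|x|\leq1,\ |v|\leq1,\ y=0\}$;
\item $\Delta_du\geq\frac12$ on $B_7$ and $u\leq0$ on $\Gamma_*$;
\item at each $(x,v,0)\in\Lambda$ we have $u=0$ and $\nabla u=(0,0,-2af(x))$.
\end{enumerate}
\end{prop}
\begin{proof}
Choose a smooth $g:\R^{c+2}\to\R^{c+1}$ with $|g|\leq1$ and $g(x)=f(x/|x|)$ for $|x|\geq\frac12$. Choose a smooth $\psi(x,v)\geq0$ that vanishes on $\Lambda$ and equals $4$ outside $A$. Let
\[
u_0=|y|^2-2a\,g(x)\cdot y-a^2\psi(x,v).
\]
Since $d=\dim P+1$, we have $\Delta_d|y|^2=2$. We can therefore fix $a\in(0,1)$ so small that $\Delta_du_0\geq1$ on $B_7$. The function $u_0$ satisfies (3), and
\begin{equation}\label{e:u0}
\begin{aligned}
u_0&\leq0&&\text{on }P,\\
u_0&\leq-a^2&&\text{if }(x,v)\in A\text{ and }y=ag(x),\\
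u_0&\leq-a^2&&\text{if }(x,v)\notin A\text{ and }|y|\leq a.
\end{aligned}
\end{equation}

Next we lower $u_0$ near a thin set. Fix $e\in S^{c+1}$, let $\ell=\{te:t\geq0\}\subset\R^{c+2}$, and let
\[
E=\{(x,v,y):x\in\ell,\ |x|\leq2,\ |v|\leq2,\ |y|=a\}.
\]
Its dimension is $1+m+c=d-2$. Let $\chi\geq0$ be a cutoff function equal to $1$ near $E$ and compactly supported in $\{|y|>a/2\}$. With $p_\tau$ as in Lemma \ref{l:polar}, set
\[
u=u_0+\lambda\chi p_\tau.
\]
Parts (1) and (2) of that lemma give $\Delta_d(\chi p_\tau)\geq-C$ with $C$ independent of $\tau$. Fix $\lambda>0$ with $\lambda C\leq\frac12$, so that $\Delta_du\geq\frac12$ on $B_7$. By part (3), we can then fix $\tau$ so that $u<0$ on $E$, and hence on the closed $\delta$-neighborhood of $E$ for some $\delta\in(0,\frac14)$. Note that $u\leq u_0$ everywhere and $u=u_0$ near $P$.

It remains to find the sphere. We hide the topology of $f$ in a thin string along $\ell$, as in the dipole construction of \cite{BCL86}. Identify $S^{c+1}\setminus\{e\}$ with a vector space by stereographic projection. Multiplying $x/|x|$ by a cutoff function that vanishes near $\ell$ then gives a smooth map $r:\R^{c+2}\to S^{c+1}\setminus\{e\}$ with $r(x)=x/|x|$ whenever $\dist(x,\ell)\geq\delta$. Put $s=f\circ r$. Since $|s|=1$, the map
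\[
\iota:\R^{k+1}\to\R^n,\qquad\iota(x,v,t)=(x,v,t\,s(x))
\]
is a smooth embedding. Let $D$ be a smooth convex body with
\[
\{|(x,v)|\leq3\}\times[0,a]\subset D\subset\{|(x,v)|\leq4\}\times[0,a].
\]
The sphere $\iota(\partial D)$ bounds the embedded disc $\iota(D)$, so it is unknotted, and it satisfies (1).

We check that $u\leq0$ on this sphere. Its points with $(x,v)\notin A$ have $|y|\leq a$, so \eqref{e:u0} applies. Over $A$ it consists of the two sheets $y=0$ and $y=as(x)$. The first is covered by \eqref{e:u0}. So is the second where $\dist(x,\ell)\geq\delta$, since $s=g$ there. The rest of the second sheet lies within $\delta$ of $E$.

Finally, insert $\Gamma_0$ in a small ball on which $u<0$, centered at a point of the sphere with $|(x,v)|>3$. The result is $\Gamma_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\Gamma=\Psi(\Gamma_*)$ be $\epsilon$-close to $\Gamma_*$ and put $u'=u\circ\Psi^{-1}$. For small $\epsilon$ we have $\Gamma\subset B_6$ and $\Delta_du'>0$ on $\overline B_6$. Also $u'\leq0$ on $\Gamma$. If $V$ spans $\Gamma$, it is supported in $\overline B_6$, so Lemma \ref{l:max} gives
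\begin{equation}\label{e:confine}
\spt V\subset\{u'\leq0\}.
\end{equation}

Fix $v$ with $|v|\leq1$, and suppose that the disc $\Psi(B\times\{v\}\times\{0\})\subset\Gamma$ contains no genuine boundary singularity. Then the conormal $\nu$ is defined and continuous on this disc. For $x\in B$, let $W(x)\in\R^{c+1}$ be the $y$-component of $d\Psi^{-1}(\nu)$ at $\Psi(x,v,0)$. It is nonzero because $\nu$ is not tangent to $\Gamma$.

If $|x|=1$, then $u'$ vanishes at $\Psi(x,v,0)$. By \eqref{e:confine}, $u'\leq0$ on the sheet $H$ of Definition \ref{d:sing}, and $\nu$ points into that sheet. Therefore
\[
0\geq du'(\nu)=-2a\,f(x)\cdot W(x),
\]
which contradicts Corollary \ref{c:mu}.

So each of these discs contains a genuine boundary singularity. The Lipschitz map $v\circ\Psi^{-1}$ thus takes the set of such singularities onto a set containing the closed unit ball of $\R^m$, and the set has positive $\cH^m$ measure.
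\end{proof}

\subsection{The Hopf tubes}\label{s24}
Now let $k\geq4$ and $n\geq k+3$ be arbitrary. Use coordinates
\[
(w,z)\in\R^{n-k+3}\times\R^{k-3}=\R^n,
\]
write $\pi(w,z)=z$, and regard $\R^6$ as a subspace of the first factor.

Let $h:S^3\to S^2$ be the Hopf map. Fix $x_0\in S^3$ and let $\sigma$ be the stereographic projection of $S^6\subset\R^4\times\R^3$ to $\R^6$ from the point $(x_0,-h(x_0))/\sqrt2$. For $\alpha\in[0,\pi/2]$ define
\[
\Phi_\alpha:S^3\to\R^6,\qquad\Phi_\alpha(x)=\sigma\big(x\sin\alpha,\ h(x)\cos\alpha\big).
\]
The center of projection is not of the form $(x\sin\alpha,h(x)\cos\alpha)$, so this is a smooth family of maps. They are embeddings for $\alpha>0$. The image of $\Phi_{\pi/2}$ is a round $3$-sphere, whose center we call $w_0$. As $\alpha\to0$ the Hopf fibres collapse onto a round $2$-sphere $S=\Phi_0(S^3)$.

Let $R_0=1+\max_{\alpha,x}|\Phi_\alpha(x)|$, and fix $L\geq4$ so large that
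\begin{equation}\label{e:L}
u_1:=|w|^2-\frac{|z|^2}{k}+4<0\qquad\text{when }|w|\leq R_0\text{ and }|z|\geq L.
\end{equation}
Choose a smooth $\beta:[0,\infty)\to[0,1]$ equal to $0$ on $[0,L+1]$ and to $1$ on $[L+2,\infty)$. Choose a nonincreasing $b:[0,L+3]\to[0,1]$ that is smooth and positive on $[0,L+3)$, equals $1$ on $[0,L+2]$, and equals $\sqrt{L+3-r}$ near $L+3$. For $\delta\in(0,\pi/2]$ let $\alpha(r)=\delta+(\pi/2-\delta)\beta(r)$ and consider
\[
\Big\{\Big(w_0+b(|z|)\big(\Phi_{\alpha(|z|)}(x)-w_0\big),\ z\Big):x\in S^3,\ |z|\leq L+3\Big\}.
\]
This is a smoothly embedded $k$-sphere. For $\delta=\pi/2$ it bounds a smooth star-shaped ball in an affine $(k+1)$-plane, and varying $\delta$ is an isotopy, so it is unknotted for every $\delta$. Insert $\Gamma_0$ in a fixed small ball contained in $\{|w|<R_0-\frac12,\ z_1>L+2\}$, where the sphere does not depend on $\delta$. Call the result $\Gamma_\delta$.

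Over $\{|z|\leq L+1\}$, the submanifold $\Gamma_\delta$ is a tube with small circular cross-sections about $S\times\R^{k-3}$. This core has dimension $k-1=d-2$. We record what we need about the tube, with constants independent of $\delta$.

\begin{lem}\label{l:tube}
Let $\delta$ be small and let $\Gamma$ be $\delta^2$-close to $\Gamma_\delta$.
\begin{enumerate}
\item $\Gamma\subset\{|w|\leq R_0\}$, and $\dist(w,S)\leq C_0\delta$ on $\Gamma\cap\{|z|\leq L\}$.
\item $\cH^k(\Gamma)\leq C$, and $\cH^k(\Gamma\cap B_r(X))\leq C\delta r^{k-1}$ for $X\in S\times\{|z|\leq1\}$ and $\delta\leq r\leq1$.
\item Suppose $\delta_j\to0$, $\Gamma_j$ is $\delta_j^2$-close to $\Gamma_{\delta_j}$, and $X_j\to X$ in $S\times\{|z|\leq1\}$. Then $\delta_j^{-1}(\Gamma_j-X_j)$ converges locally in $C^2$ to $Y\times\partial D$, where $Y$ is the tangent space of $S\times\R^{k-3}$ at $X$ and $D\subset Y^\perp$ is a flat round $2$-disc.
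\end{enumerate}
\end{lem}
\begin{proof}
Before stereographic projection, a point of the tube is $(\delta x,h(x))+O(\delta^2)$. Since $h$ is a submersion whose fibres are great circles, the rescalings by $\delta^{-1}$ about $(0,p)$ converge smoothly to $h^{-1}(p)\times T_pS^2$, uniformly in $p\in S^2$. The map $\sigma$ is conformal, so it takes this limit to a round cylinder. The perturbation tends to zero in $C^2$ after rescaling. This proves (3). The bounds in (1) and (2) follow from the same description and the smooth dependence of $\Phi_\alpha$ on $\alpha\in[0,\pi/2]$.
\end{proof}

The next result says that every solution fills the middle of the tube in the obvious way.

\begin{prop}\label{p:fill}
For all sufficiently small $\delta$ the following holds. Let $\Gamma$ be $\delta^2$-close to $\Gamma_\delta$ and let $V$ span $\Gamma$. Then in $\{|z|<1\}$ we have $V=|M|$ for a smooth embedded submanifold $M$ with boundary $\Gamma\cap\{|z|<1\}$. Moreover, the nearest point projection $M\to S\times\{|z|<1\}$ is a fibre bundle whose fibre is a closed $2$-disc.
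\end{prop}
\begin{proof}
It suffices to consider a sequence $\delta_j\to0$, with corresponding $\Gamma_j$ and $V_j$, and prove the conclusion for large $j$.

\emph{Step 1. For each $\gamma>0$ and all large $j$, we have $\dist(w,S)<\gamma$ on $\spt V_j\cap\{|z|\leq3\}$.}
The function $u_1$ in \eqref{e:L} satisfies $\Delta_du_1=8-2(k-3)/k>0$, and $u_1>1$ when $|z|\leq3$. Apply Lemma \ref{l:polar} to $E=S\times\{|z|\leq L+1\}$. Choose $\lambda>0$ so that $\lambda p_\tau\geq-1$ on $\{\dist(\cdot,E)\geq\gamma\}$ for all $\tau$. Then choose $\tau$ so that $u=u_1+\lambda p_\tau$ is negative on $E$.

For large $j$, Lemma \ref{l:tube}(1) shows that $u<0$ on $\Gamma_j\cap\{|z|\leq L\}$. By \eqref{e:L}, $u<0$ on the rest of $\Gamma_j$. Lemma \ref{l:max} now gives $u\leq0$ on $\spt V_j$. But $u>0$ where $|z|\leq3$ and $\dist(w,S)\geq\gamma$, which proves the claim.

\emph{Step 2. For large $j$, we have $\dist(w,S)\leq C_0\delta_j$ on $\spt V_j\cap\{|z|\leq2\}$.}
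Let $q=\dist(w,S)^2$. On $\{q<\gamma^2\}$, for small $\gamma$, the Hessian of $q$ has $d-2$ eigenvalues of size $O(\gamma)$ and all the others equal $2$. Hence $\Delta_dq\geq4-O(\gamma)$ there. Fix a smooth $\zeta(z)\geq0$ equal to $0$ for $|z|\leq2$ and to $1$ for $|z|\geq\frac52$, and let
\[
u=q-C_0^2\delta_j^2-\gamma^2\zeta(z)\qquad\text{on }U=\{q<\gamma^2,\ |z|<3\}.
\]
For a fixed small $\gamma$ we have $\Delta_du>0$ on $U$. Also $u\leq0$ on $\Gamma_j\cap U$ and $u<0$ on $U\cap\{|z|\geq\frac52\}$. By Step 1, the sets $\spt V_j\cap U\cap\{u\geq\eta\}$ are compact for large $j$. Lemma \ref{l:max} gives the claim.

\emph{Step 3. The mass is bounded at scale $\delta_j$.}
Let $X_j\in S\times\{|z|\leq1\}$ be arbitrary and let $\rho\geq\delta_j$. Insert the vector field $Z(X)=\nabla\kappa_\rho(X-X_j)$ in \eqref{e:span}. By \eqref{e:kernel},
\[
\rho^{-d}\|V_j\|(B_\rho(X_j))\leq C\int_{\Gamma_j}\big(|X-X_j|^2+\delta_j^2\big)^{-k/2}\,d\cH^k(X).
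\]
By Lemma \ref{l:tube}(2), the dyadic shell of radius $r\in[\delta_j,1]$ contributes at most $C\delta_j/r$ to the integral. The ball of radius $\delta_j$ and the complement of the unit ball each contribute at most $C$. So the right side is bounded independently of $j$ and $\rho$.

\emph{Step 4. The blow-up is a solid cylinder.}
Translate $X_j$ to the origin and rescale by $\delta_j^{-1}$. By Step 3, Lemma \ref{l:tube}(3) and Theorem \ref{t:allard}, a subsequence converges to an integral varifold $V_\infty$ with
\[
Y\times\partial D\subset\spt V_\infty,\qquad\|\delta V_\infty\|\leq\cH^k\llcorner(Y\times\partial D).
\]
Write points as $(\xi,\omega)\in Y\times Y^\perp$. By Step 2, $|\omega|\leq C_0$ on $\spt V_\infty$.

Let $\overline B_R(\omega_0)\subset Y^\perp$ be any closed ball containing $\partial D$, and let
\[
u=|\omega-\omega_0|^2-R^2-t|\xi|^2.
\]
Since $\dim Y=d-2$, we have $\Delta_du=4-2t(d-2)>0$ for small $t>0$. The set $\spt V_\infty\cap\{u\geq0\}$ is compact, and $u\leq0$ on $Y\times\partial D$. Lemma \ref{l:max} gives $u\leq0$ on $\spt V_\infty$. Letting $t\to0$ and intersecting over all such balls, we obtain $\spt V_\infty\subset Y\times D$.

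The constancy theorem \cite[\S41]{S83} shows that $V_\infty=\theta\,|Y\times D|$ for an integer $\theta$. It is positive because $V_\infty\neq0$. It is at most $1$ because $\|\delta V_\infty\|=\theta\,\cH^k\llcorner(Y\times\partial D)$. Thus $\theta=1$.

By Theorem \ref{t:allard}, the rescaled $V_j$ are smooth multiplicity one submanifolds in any fixed ball and converge in $C^1$ to $Y\times D$. The rescaled nearest point projections converge smoothly to the orthogonal projection onto $Y$. So near $X_j$ the projection is a submersion on both $\spt V_j$ and $\Gamma_j$. By Step 2 its entire fibre over $X_j$ lies in $\overline B_{C_0\delta_j}(X_j)$, and so it is a disc. As the points $X_j$ were arbitrary, the proposition follows from Ehresmann's theorem.
\end{proof}

\subsection{Obstruction to smoothness}\label{s25}
We now cut a supposed smooth solution along a ray in the $z$ variable.

\begin{proof}[Proof of Theorem \ref{t1}]
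Fix $\delta$ as in Proposition \ref{p:fill} and let $\Gamma_*=\Gamma_\delta$. Consider rays $\ell=z_0+[0,\infty)e$ in $\R^{k-3}$, where $e\in S^{k-4}$ has first coordinate $e_1\leq-\frac12$. If $z_0=0$, then $\pi|_{\Gamma_*}$ is transverse to $\ell$ and to its endpoint, and $\pi^{-1}(\ell)$ misses the inserted copy of $\Gamma_0$. The set $\Gamma_*\cap\pi^{-1}(\ell)$ is a family of $3$-spheres shrinking to a point, and is thus a $4$-ball. Transverse intersections are stable, and the set of admissible $e$ is compact. So there is $\epsilon\in(0,\delta^2)$ such that
\begin{equation}\label{e:ball}
\Gamma\cap\pi^{-1}(\ell)\cong B^4
\end{equation}
whenever $\Gamma$ is $\epsilon$-close to $\Gamma_*$, $|z_0|<\epsilon$ and $e_1\leq-\frac12$.

Statement (1) is the case $K=\emptyset$ of statement (2). Suppose then that $V$ spans such a $\Gamma$ and is smooth outside $K$, with $\cH^{k-4}(K)=0$. We may assume $K\subset\spt V$, so that $K$ is compact. Let $F:N\to\R^n\setminus K$ be as in Definition \ref{d:sing}.

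Choose $z_0\notin\pi(K)$ with $|z_0|<\epsilon$. Radial projection from $z_0$ is Lipschitz on $\pi(K)$, so it maps $\pi(K)$ to an $\cH^{k-4}$-null subset of $S^{k-4}$. Together with Sard's theorem, this lets us choose $e$ with $e_1\leq-\frac12$ such that $\ell$ misses $\pi(K)$ and the open ray is transverse to $\pi\circ F$ on both $N$ and $\partial N$. When $k=4$, this just says that $K$ is empty and $e=-1$.

By Proposition \ref{p:fill}, $V$ is a multiplicity one embedded submanifold $M$ over $\{|z|<1\}$. Hence $F$ is a diffeomorphism from the part of $N$ lying over this region onto $M\setminus K$. In particular, $z_0$ is a regular value of $\pi\circ F$ on $N$ and $\partial N$. Therefore
\[
Q=(\pi\circ F)^{-1}(\ell)
\]
is a $5$-manifold with corners. It is compact because $F$ is proper and $\spt V\cap\pi^{-1}(\ell)$ is a compact set disjoint from $K$.

The boundary of $Q$ consists of two pieces glued along a $3$-sphere. One is the $4$-ball in \eqref{e:ball}. The other is $M\cap\pi^{-1}(z_0)$, which is a disc bundle over $S\cong S^2$ by Proposition \ref{p:fill}. It follows that
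\[
\chi(\partial Q)=\chi(B^4)+\chi(S^2)-\chi(S^3)=3.
\]
But $\chi(\partial Q)=2\chi(Q)$ for every compact manifold $Q$ of odd dimension, orientable or not. This contradiction completes the proof.
\end{proof}

\begin{rem}
The disc bundle in this proof has boundary $S^3$, so its Euler number is $\pm1$ and $\partial Q$ is homeomorphic to $\mathbb{CP}^2$. The parity of the self-intersection of its zero section is the analogue here of the sign in \cite{G24}, which there decides between the summands $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}^2$.
\end{rem}

\section{Implications}

\subsection{Generic regularity of area-minimizing currents}
We conclude by specializing to the oriented Plateau problem. For a minimizer $T$, let $\mathrm{Sing}(T)$ be the union of its interior and boundary singular sets, as defined in \cite{DDHM}.

\begin{cor}\label{c:min}
Let $d\geq5$ and $c\geq2$.
\begin{enumerate}
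\item There is a nonempty open set of unknotted $(d-1)$-spheres $\Gamma\subset\R^{d+c}$ for which every area-minimizing integral current $T$ with boundary $\Gamma$ satisfies $\cH^{d-5}(\mathrm{Sing}(T))>0$.
\item If $d\geq c+3$, there is a nonempty open set of unknotted $(d-1)$-spheres $\Gamma\subset\R^{d+c}$ for which every such $T$ satisfies $\cH^{d-c-3}(\mathrm{Sing}(T)\cap\Gamma)>0$.
\end{enumerate}
Both sets contain real analytic spheres.
\end{cor}
\begin{proof}
The current $T$ is supported in the convex hull of $\Gamma$, and its support contains $\Gamma$. Let $\phi_t$ be the flow of a compactly supported vector field $Z$. The current $(\phi_t)_\#T$, corrected by the cylinder swept out by $\Gamma$, is a competitor for $T$. That cylinder has mass at most $|t|\int_\Gamma|Z|+o(t)$. Letting $t\to0$ from both sides gives \eqref{e:span}, so the varifold of $T$ spans $\Gamma$.

Since $\Gamma$ is connected, $T$ is a multiplicity one submanifold with boundary $\Gamma$ near each regular boundary point \cite[Corollary 1.10]{DDHM}. Thus the varifold is smooth outside $\mathrm{Sing}(T)$, and its genuine boundary singularities lie in $\mathrm{Sing}(T)\cap\Gamma$. Now apply Theorems \ref{t1} and \ref{t2}, noting that $k-4=d-5$ and $2k-1-n=d-c-3$. The last assertion holds because analytic embeddings are dense among smooth ones.
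\end{proof}

The bound $d-5$ is the one Liu \cite{L22} obtains from cobordism for $c\geq3$ and specially constructed metrics. Corollary \ref{c:min} gives it for the Euclidean metric and includes $c=2$.

Some questions remain open. In codimension two, the singularities we are able to locate lie on $\Gamma$. Our results therefore neither prove nor disprove Liu's conjecture for cycles in closed manifolds, which concerns interior points. We do not identify the tangent cones at the singularities, and we do not know whether genuine boundary singularities can persist when $n\geq2k$. Finally, our arguments need $k\geq4$. They leave undecided whether a generic unknotted sphere of dimension $2$ or $3$ bounds a smooth minimal submanifold in codimension at least two.

\end{document}
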